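# Kemperman's structure theorem for arbitrary excess

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a structure theorem for finite sets with $|A+B|=|A|+|B|+r$ in an arbitrary abelian group, for every $r$. The cases $r=-1$ and $r=0$ are due to Kemperman and Grynkiewicz. We deduce that Kneser's theorem is linearly stable, and that the conclusion of Freiman's $3k-4$ theorem extends to all abelian groups in a linear range of $r$. Nothing is assumed about the densities or the relative sizes of the sets.

## 1. Introduction

Let $A,B$ be finite nonempty subsets of an abelian group $G$. The *excess* of the pair is $r=|A+B|-|A|-|B|$. Put $\operatorname{Stab}X=\{t:X+t=X\}$. A set $X$ is *$H$-periodic* if $X+H=X$, and *aperiodic* if $\operatorname{Stab}X=0$. Kneser's theorem gives $r\ge-|\operatorname{Stab}(A+B)|$.

The pair is *saturated* if neither set can be enlarged without enlarging $A+B$. Every pair lies in a saturated pair with the same sumset, and that pair descends to $G/\operatorname{Stab}(A+B)$. The basic inverse problem is therefore to describe the saturated pairs with aperiodic sumset and given excess.

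### Previous results

* **Arbitrary abelian groups.** Kemperman [Ke] solved the case $r=-1$, and Grynkiewicz [G1] the case $r=0$. Hamidoune [H2, H3] reproved both by the isoperimetric method, and suggested in [H2] that other small values of $r$ might be accessible. To my knowledge, no such theorem was known for any $r\ge1$.
* **$\mathbb Z$ and $\mathbb Z/p\mathbb Z$.** The $3k-4$ theorem [F, LS, BG] and its partial analogue modulo $p$ (see [G2]) allow $r$ to be a fixed proportion of the sizes of the sets.
* **Equal summands in cyclic groups.** Lev [L], improving on [DF], treats $|A+A|<\frac94|A|$. Sets of density above $1/30000$ in a coset are left undescribed.
* **Dense sets.** Griesmer [Gr], extending Tao [T], gives an approximate description in compact abelian groups when both sets have density above $\varepsilon$ and the normalized excess is below an unspecified $\delta(\varepsilon)$. Quantitative results for connected groups are in [CI].

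### New results

Let $H$ be a finite proper subgroup with $G/H$ cyclic, and fix a generator of $G/H$. An *$H$-progression* is the preimage of an interval of $G/H$. A pair of excess $r$ has *Freiman structure in $G$* if, for some such $H$ and generator, there are $H$-progressions $P_A\supseteq A$, $P_B\supseteq B$ and $P\subseteq A+B$ with
$$|P_A\setminus A|,\quad |P_B\setminus B|,\quad |(A+B)\setminus P|\ \le\ r+|H| .$$
For $G=\mathbb Z$ this is the sharp conclusion of the $3k-4$ theorem. In the following theorems $K$ is an absolute constant.

**Theorem 1 (structure).** *Let $(A,B)$ be saturated, of excess $r\ge0$, with $A+B$ aperiodic. After translating $A$ and $B$, there is a subgroup $L$, possibly $G$, such that:*

1. *$A_1=A\cap L$ and $B_1=B\cap L$ are nonempty, and $A\setminus L$ and $B\setminus L$ are $L$-periodic.*
2. *The images in $G/L$ satisfy $|\bar A+\bar B|=|\bar A|+|\bar B|-1$, and $0$ has exactly one representation in $\bar A+\bar B$.*
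3. *The pair $(A_1,B_1)$ has excess $r$, and either*
   * *(a) $\min(|A_1|,|B_1|,|L\setminus(A_1+B_1)|)<K(r+1)$, or*
   * *(b) $(A_1,B_1)$ has Freiman structure in $L$, and each of $A_1,B_1,A_1+B_1$ differs from an $H$-progression by at most $K(r+1)$ elements.*

The pairs in (2) are classified by Kemperman's theorem. Conversely, (1) and (2) imply that $(A,B)$ and $(A_1,B_1)$ have the same excess. The threshold in (a) is optimal up to the value of $K$: take $A=\{1,\dots,n\}\times\{0\}$ and $B=A\cup\{(0,1)\}$ in $\mathbb Z^2$, where $r=n-2$.

**Theorem 2 (stability of Kneser's theorem).** *Let $A,B$ be any finite nonempty subsets of an abelian group. Put $H_0=\operatorname{Stab}(A+B)$ and write $|A+B|=|A|+|B|-|H_0|+u$. There are finite nonempty sets $A',B'$ with $|A'+B'|\le|A'|+|B'|-|H_0|$ and*
$$|A\triangle A'|+|B\triangle B'|+|(A+B)\triangle(A'+B')|\le Ku .$$

The left side is at least $u$ for all such $A',B'$, so this too is optimal up to $K$.

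It follows that a pair of excess $r\ge0$ is within $O(r)$ elements of a pair of excess at most $0$. Indeed, saturating it one element at a time either reaches excess $0$, or ends with an excess in $[1,r]$ that is divisible by $|H_0|$. For ordinary sumsets in finite groups, this is Griesmer's approximation theorem with linear dependence and no density hypothesis.

**Theorem 3 (a Freiman theorem in every abelian group).** *Let $(A,B)$ have excess $r\ge0$, with $A+B$ aperiodic. Suppose that each of $A$, $B$ and $G\setminus(A+B)$ has at least $K(r+1)$ elements and lies in no coset of a proper subgroup. Then $(A,B)$ has Freiman structure in $G$.*

The constant $K$ is effective but not optimized. In $\mathbb Z$ and $\mathbb Z/p\mathbb Z$ the known constants are better, and the sharp $3k-4$ conjecture modulo $p$ is not addressed here.

The proofs assume only the theorems of Kneser and Kemperman. Trios and the filling operation come from Boothby, DeVos and Montejano [BDM], and atoms from Hamidoune [H1]. The idea of recovering a homomorphism from the function $t\mapsto|A\setminus(A+t)|$ appears in [T].

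## 2. Trios

A *triple* $T=(A,B,C)$ consists of three nonempty subsets of $G$. If $G$ is infinite, two must be finite and one cofinite, of size $\infty$. Its *deficiency* is $\delta(T)=|A|+|B|-|G\setminus C|$, where $C$ is a largest set. The *distance* between two triples is the sum of the sizes of the three symmetric differences. We freely permute the sets, and translate them by three elements with sum zero.

A *solution* is an $(a,b,c)\in A\times B\times C$ with $a+b+c=0$. A *solution mod $H$* is a solution of the image triple $T/H$ in $G/H$. A *trio* is a triple with no solution.

Every trio lies in a maximal one, obtained by enlarging each set in turn as far as possible. The three sets of a maximal trio have the same stabilizer, called its *period*, which is finite and proper. Saturated pairs of excess $r$ with $A+B\ne G$ correspond to the maximal trios $(A,B,G\setminus-(A+B))$ of deficiency $-r$.

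The *trace* of $X$ on a coset $R$ is $X\cap R$. The coset is *partial* for $X$ if $\emptyset\ne X\cap R\ne R$. We use four standard facts.

**(F1)** (Kneser's theorem; see [BDM].) A maximal trio with period $L$ and $\delta>0$ has $\delta=|L|$.

**(F2)** In a solution of a trio modulo a finite subgroup $H$, any two of the three traces have at most $|H|$ elements in total. In a maximal trio, the partial cosets of any subgroup are exactly those that occur in solutions modulo it. So a maximal aperiodic trio has a solution modulo every nonzero subgroup.

Let $\emptyset\ne X\ne G$ be finite or cofinite. For a finite set $W$ and any $w\in W$, put
$$\delta_X(W)=|W|-|(X+W)\setminus(X+w)|.$$
If $X+W\neq G$, this is the deficiency of the trio $(X,W,G\setminus-(X+W))$. Let $h(X)$ be the largest deficiency of a trio having $X$ as one of its sets. Extending the trio just mentioned to a maximal one and using (F1) gives the next fact.

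**(F3)** If $X+W\ne G$ and $\delta_X(W)>0$, then $\delta_X(W)\le\delta_X(\operatorname{Stab}(X+W))$. Hence $h(X)$ is the maximum of $\delta_X(L)=|L|-|(X+L)\setminus X|$ over finite subgroups $L$ with $X+L\ne G$.

**(F4)** For finite $X$ we have $|X+W|\ge\min(|G|,|X|+|W|-h(X))$. If $X$ lies in a coset of a finite proper subgroup, then $h(X)=|X|$, and exactly those subgroups attain the maximum. Otherwise $h(X)\le|X|/2$, because $\delta_X(L)\le\min(|L|,|X|-|L|)$.

**Filling.** Let $(A,B,C)$ be a trio, $L$ a finite subgroup, and $R$ an $L$-coset with $W=B\cap R\ne\emptyset$. To *fill* $R$ is to replace $B$ by $B\cup R$ and $C$ by $C\setminus-(A+R)$. This deletes certain whole traces from $C$, of total size at most $|(A+R)\setminus(A+W)|\le|(A+L)\setminus A|$. So the deficiency changes by at least
$$\delta_A(L)-\delta_A(W).\tag{1}$$
If the third set stays nonempty, the result is a trio and has deficiency at most $h(A)$. Cosets meeting $C$ are filled in the same way. If the original trio is maximal and $R$ is partial, then $A+W\ne A+R$.

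**Reducible trios.** Let $T$ be maximal and aperiodic, with $\delta(T)=-r\le0$. Call $T$ *reducible via $L$* if $L$ is a proper subgroup, $|L|>2r+1$, and $T$ has exactly one solution mod $L$. Translate that solution to $(0,0,0)$. By (F2), no coset other than $L$ is partial. The traces on $L$ form a maximal aperiodic trio $T_L$ in $L$, the *core*.

The core also has deficiency $-r$. If $L$ is infinite, this holds because both finite sets lie in $L$. If $L$ is finite, then
$$\delta(T)=\delta(T_L)+(\delta(T/L)-2)|L|,\qquad -|L|<\delta(T_L)\le|L|/2,$$
which forces $\delta(T/L)=2$ and $\delta(T_L)=-r$.

**Linear trios.** When discussing trios, we also count the complement of a finite interval of $\mathbb Z$ as an interval. A trio of deficiency $-r$ is *$D$-linear* if, for some finite proper $H$ with $G/H$ cyclic and some generator of $G/H$:

* **(L1)** each of its sets lies in an $H$-progression with at most $r+|H|$ further elements;
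* **(L2)** it is within distance $D$ of a trio of $H$-progressions with $\delta\ge0$.

The three theorems will follow from this proposition.

**Proposition 4.** *There is an absolute constant $K_0$ with the following property. A maximal aperiodic trio of deficiency $-r\le0$, all of whose sets have at least $K_0(r+1)$ elements, is reducible or $K_0(r+1)$-linear.*

## 3. Trios containing a set with large $h$

**Lemma 5.** *Let $r\ge0$ and $k\ge20(r+1)$. Let $T$ be a maximal trio with $\delta(T)\ge-r$. Suppose that all three sets have at least $k$ elements, and that $h(X)\ge k$ for one of them. Then there is a finite proper subgroup $L$ with $|L|\ge k/3$ such that either*

* *(a) $T$ has at most one solution mod $L$, or*
* *(b) $T$ is within distance $5r$ of an $L$-periodic triple.*

*Proof.* If one of the sets lies in a coset of a finite proper subgroup, call it $A$. Otherwise let $A$ be any of the sets with $h(A)\ge k$. In both cases $h:=h(A)\ge k$.

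Let $H$ be a subgroup of least order with $A+H\ne G$ and $\delta_A(H)=h$. Put $e=|(A+H)\setminus A|=|H|-h$. If $B$ or $C$ lies in one $H$-coset, then so does $A$, by its choice and (F4), and (a) holds with $L=H$. So assume that $B$ and $C$ each meet at least two $H$-cosets.

*Case 1: the trace $W$ of $B$ or $C$ on some partial $H$-coset $R$ has $\delta_A(W)\ge(h-r)/2$.*

Let $L=\operatorname{Stab}(A+W)$. Then $A+H$ is $L$-periodic, so $|H+L|-e=\delta_A(H+L)\le h$. Thus $L\le H$, and $L\ne H$ because $A+W\ne A+R$.

By the minimality of $H$ we have $\delta_A(L)<h$. These two numbers are congruent modulo $|L|$, so
$$h\ge\delta_A(L)+|L|=2\delta_A(L)+|(A+L)\setminus A| .$$
By (F3), $\delta_A(L)\ge(h-r)/2$. Hence $|(A+L)\setminus A|\le r$ and $|L|\ge(h-r)/2>\max(8r,k/3)$.

By (F2), the trace of $B$ or $C$ on a partial $L$-coset has at most $r$ elements. Filling such a coset deletes at most $r$ elements and raises $\delta$ by at least $|L|-2r$. If $B$ had three partial $L$-cosets, filling them would give a trio with
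$$\delta\ge3|L|-7r>2|L|+r\ge h,$$
which is impossible. So $B$ has at most two, as does $C$. This gives (b).

*Case 2: there is no such trace.*

By (1), filling any partial $H$-coset raises $\delta$ by more than $(h+r)/2$. So two successive fillings cannot produce a trio.

Since $|B|+|C|\ge|G\setminus A|-r\ge|H|+e-r>2e$, we may assume that $|C|>e$. Suppose that $B$ has distinct partial cosets $R,R'$. Filling $R$ gives a trio $(A,B\cup R,C')$. Filling $R'$ next must empty $C'$, so $C'\subseteq-(A+R')$.

Take a coset $Q$ meeting $C'$. It occurs in a solution of $T$ mod $H$, so it is partial for $C$. Also $C'\cap Q=C\cap Q$. Now fill $Q$ instead of $R'$. The coset $R$ survives, so two fillings have produced a trio, a contradiction.

Thus $B$ has at most one partial coset. It therefore contains a full coset, so $|B|>e$, and the same argument applies to $C$. By (F2), (a) holds with $L=H$. ∎

## 4. Nearly periodic trios

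We use the following part of Kemperman's theorem ([Ke]; see also [H2, Theorem 2]).

> Let $X,Y$ be finite subsets of $G\neq0$ with $|X+Y|=|X|+|Y|-1$, and suppose that some element of $X+Y$ has exactly one representation. Then there are a subgroup $H\ne0$ and partitions $X=X_0\cup X_1$ and $Y=Y_0\cup Y_1$ as follows. The sets $X_0,Y_0$ are $H$-periodic. The sets $X_1,Y_1$ are nonempty and each lies in one $H$-coset. The coset $X_1+Y_1+H$ has exactly one representation modulo $H$. If $H=G$, then one of $X,Y$ is a singleton, or $X+Y$ is a coset, or $X,Y$ are arithmetic progressions with a common difference.

**Lemma 6.** *Let $(X,Y,Z)$ be a triple with $\delta=2$ and exactly one solution $(x,y,z)$. Suppose that $X,Y$ are finite and that all three sets have at least two elements. Then either*

* *(i) the triple has exactly one solution modulo some nonzero proper subgroup, or*
* *(ii) $G$ is cyclic and, after translating so that $x=y=z=0$ and choosing a generator, $X=[0,i]$, $Y=[0,j]$ and $Z=G\setminus[-i-j,-1]$.*

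*Proof.* The trio $(X\setminus\{x\},Y,Z)$ has deficiency $1$. Suppose it is not maximal. By (F1), it lies in a maximal trio with period $L\ne0$ and with $|L|-1$ further elements. Every solution of $(X,Y,Z)$ mod $L$ then has the form $(x+L,R,Q)$. If $(R,Q)\neq(y+L,z+L)$, then $|Y\cap R|+|Z\cap Q|\le|L|$, which would require $|L|$ further elements. So (i) holds.

We may therefore assume that deleting any one of $x,y,z$ gives a maximal trio. By (F1) these trios are aperiodic. Also $Z\setminus\{z\}=G\setminus-(X+Y)$. Apply Kemperman's theorem to $X,Y$.

Suppose that $H\ne G$. If $x+y\in X_1+Y_1+H$, then every other pair of cosets sums to a full coset of $X+Y$ that avoids $-Z$, and (i) holds. Otherwise we may assume that $y\in Y_0$. Uniqueness of the solution forces $X_1=\{x\}$. Then $X\setminus\{x\}$ is periodic, a contradiction.

Suppose that $H=G$. If $X+Y$ lies in a coset of a proper subgroup, then (i) holds. Otherwise, since $X+Y\ne G$, the sets $X,Y$ are progressions whose difference generates $G$. Only the two ends of $X+Y$ are uniquely represented, and (ii) follows. ∎

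**Lemma 7.** *Let $T=(A,B,C)$ be a maximal aperiodic trio of deficiency $-r\le0$. Suppose that $T$ is within distance $D$ of an $H$-periodic triple $T^+$, where $D\ge r+1$ and $|H|>2D$. Then $T$ is reducible or $D$-linear.*

*Proof.* Enlarge $H$ to the common stabilizer of the sets of $T^+$. Call an $H$-coset a *stray* of a set of $T$ if it meets that set but not the corresponding set of $T^+$.

By (F2), every solution of $T$ mod $H$ uses at least two strays, and such a solution exists. So $T^+$ is a trio, and it remains one when all the strays of any one set are added. Its deficiency is a multiple of $|H|$ of absolute value at most $D+r$, so $\delta(T^+)=0$.

*Case 1: some $H$-periodic trio containing $T^+$ has $\delta\ge2|H|$.*

Extend it to a maximal $H$-periodic trio $U$. By (F1), its period $L$ strictly contains $H$, and $U$ has exactly $|L|$ elements outside $T^+$. Call these elements *holes*.

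Since $T\ne U$ and $T$ is maximal, some element of $T$ lies outside $U$, say $a\in A$. By the maximality of $U$, there are $L$-cosets $R,Q$ in its second and third sets with $-a\in R+Q$. For any such $R,Q$ we have $|B\cap R|+|C\cap Q|\le|L|$. So $R$ and $Q$ together contain at least $|L|-D$ holes. Holes come in whole $H$-cosets, so $R$ and $Q$ contain all of them.

Neither $R$ nor $Q$ contains all the holes alone, since $T^+$ is not $L$-periodic. Thus the holes determine which two sets are involved, and determine the cosets $R,Q$. Hence every element of $T$ outside $U$ belongs to $A\cap-(R+Q)$, and the only possible solution mod $L$ is $(-(R+Q),R,Q)$. So $T$ is reducible.

*Case 2: there is no such trio.*

Each set now has at most one stray. If there are only two strays, there is one solution mod $H$ and $T$ is reducible. So suppose there are three.

Work in $G/H$. Write $T^+/H=(X,Y,Z)$ with $Z$ largest, let $x,y,z$ be the strays, and put $s=x+y+z$. Adding any one stray gives a maximal trio of deficiency $1$. In particular, $X$ is aperiodic.

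The triple $T'=(X\cup\{x\},Y\cup\{y\},Z)$ has deficiency $2$, so it has a solution. Its only possible solution is $(x,y,z-s)$. Thus $z-s\in Z$, and likewise $x-s\in X$ and $y-s\in Y$.

If $|Z|=1$, then $|G/H|=3$ and all the sets concerned are intervals. Otherwise apply Lemma 6 to $T'$.

Suppose that (i) holds, with subgroup $\Lambda$. By the maximality just noted, $X\setminus(x+\Lambda)$ and $Y\setminus(y+\Lambda)$ are $\Lambda$-periodic. If $s\notin\Lambda$, then $y-s+\Lambda\subseteq Y$. Since $(X,Y,Z\cup\{z\})$ is a trio, $X$ then avoids $x+\Lambda$ and is $\Lambda$-periodic, a contradiction. So $s\in\Lambda$. Then $T/H$ and $T'$ have the same image mod $\Lambda$, and $T$ is reducible.

Suppose that (ii) holds. Then $X=[1,i]$ and $Y=[1,j]$. Also $z=-1$, since $z\notin Z$ and $-z\notin X+Y$.

It remains to treat the situation in which $X,Y,Z$ are intervals, both with and without their strays. Here $T^+$ gives (L2). Let $\alpha,\beta,\gamma$ count the elements of $A,B,C$ outside $T^+$. Let $\alpha',\beta',\gamma'$ count the elements of $T^+$ missing from them. Then
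$$\alpha'+\beta'+\gamma'-\alpha-\beta-\gamma=r.$$
Applying (F2) to $(x,y-s,z)$ and $(x,y,z-s)$ gives $\beta'\ge\gamma$ and $\gamma'\ge\beta$. Hence $|(A+H)\setminus A|=|H|-\alpha+\alpha'\le|H|+r$. The same holds for $B$ and $C$, which proves (L1). ∎

## 5. Seminorms that grow like a line

From now on, all implied constants are absolute.

**Lemma 8.** *Let $d:G\to\mathbb Z_{\ge0}$ be symmetric and subadditive, with $d(0)=0$. Put $V_\rho=\{x:d(x)\le\rho\}$. Let $E\ge1$ and let $R/E$ be sufficiently large. Suppose that*
$$|V_\rho|\le2\rho+E,\qquad|V_\rho+V_\sigma|\ge2(\rho+\sigma)-E\qquad(\rho,\sigma\ge0,\ \rho+\sigma\le R).$$
*Then there are a subgroup $H\subseteq V_{O(E)}$ of order $O(E)$ and an element $g$ such that $V_{R/1000}\subseteq H+\mathbb Zg$ and*
$$d(jg)\le1.1\,j|H|+O(E)\qquad(0\le j|H|\le R/1000).$$

*Proof.* Taking $\sigma=0$ gives $|V_\rho|\ge2\rho-E$. So, below $R$, a shell $\{\alpha\le d\le\beta\}$ has at most $2(\beta-\alpha)+O(E)$ elements, and every interval $(\rho,\rho+2E]$ contains a value of $d$. Moreover,
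$$d(v)\le\rho+\sigma\le R/2\quad\Longrightarrow\quad v\in V_\rho+V_{\sigma+4E}.\tag{2}$$
Indeed, $V_\rho+V_{\sigma+2E}$ misses at most $2E$ points of $V_{\rho+\sigma+2E}$, so it meets $v+V_{2E}$.

Put $m=R/10$. By (2), there are $w,w'$ with $d(w),d(w')=m+O(E)$ and $d(w-w')=2m+O(E)$. The balls $w+V_{m/2}$ and $w'+V_{m/2}$ are disjoint. Define
$$\psi(x)=d(w+x)-d(w),\qquad\text{so that}\qquad|\psi(x+y)-\psi(x)|\le d(y).$$

*Claim 1: $d(x)=|\psi(x)|+O(E)$ for $x\in V_{m/4}$.*

Let $\tau$ be a large constant multiple of $E$, and put $\sigma=|\psi(x)|+\tau$. The balls $w+V_\sigma$, $w'+V_\sigma$ and $w+x+V_\tau$ lie in one shell of size $4\sigma+O(E)$. Their sizes total at least $4\sigma+2\tau-3E$. The second is disjoint from the other two, so the first meets the third. Thus $d(x)\le|\psi(x)|+2\tau$. The bound $|\psi(x)|\le d(x)$ is immediate.

*Claim 2: for $\sigma\le m/2$, both $V_\sigma\cap\{\psi\le0\}$ and $V_\sigma\cap\{\psi>0\}$ have $\sigma+O(E)$ elements.*

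We may assume that $\sigma>8E$. By (2), there is $w_0\in w+V_{\sigma/2}$ with $d(w_0)\le d(w)-\sigma/2+4E$. The ball $w_0+V_{\sigma/2-4E}$ shows that at least $\sigma-O(E)$ points of $w+V_\sigma$ have $d\le d(w)$. The same holds for $w'$. These two sets of points are disjoint and lie in one shell of size $2\sigma+O(E)$. So each has $\sigma+O(E)$ elements, which proves the claim.

*A local homomorphism.* Let $\chi$ be the indicator function of $\{\psi>0\}$. For $x\in U:=V_{m/40}$, put
$$\phi(x)=\sum_{y\in V_{m/8}}\big(\chi(y+x)-\chi(y)\big).$$
If $y\in V_{m/4}$ and $\chi(y+x)\ne\chi(y)$, then $|\psi(y)|\le d(x)$. By Claim 1,
$$d(y)\le d(x)+O(E).\tag{3}$$
So the range of summation can be translated by any element of $U$ without changing the sum. Consequently $\phi(x+x')=\phi(x)+\phi(x')$ whenever $x,x',x+x'\in U$.

Suppose that $\psi(x)>0$. Every $y$ with $\psi(y)\le0$ and $d(y)<\psi(x)$ contributes $+1$. By (3) and the two claims, there are therefore $d(x)+O(E)$ terms equal to $+1$. If $y$ contributes $-1$, then
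$$0\ge\psi(x+y)\ge\psi(x)-d(y)\ge-O(E).$$
By Claim 1, there are only $O(E)$ such $y$. The case $\psi(x)\le0$ is symmetric. Hence
$$|\phi(x)|=d(x)+O(E)\qquad(x\in U).\tag{4}$$

By (4), $H=\{x\in U:\phi(x)=0\}$ lies in $V_{O(E)}$. It is therefore a subgroup, of order $O(E)$. Let $q=\phi(g)$ be the least positive value of $\phi$. The values of $d$ have gaps $O(E)$, so $q=O(E)$ and $d(g)=O(E)$. Induction using (4) gives $\phi(jg)=jq$ and $d(jg)=jq+O(E)$ for $0\le jq\le m/50$.

Starting from any $x\in V_{m/100}$, repeatedly add $g$ or $-g$ so as to reduce $|\phi|$ below $q$. By (4) we stay in $U$, and we end in $H$. Thus $V_{m/100}$ is covered by $(m/50+O(E))/q$ cosets $jg+H$. Since $|V_{m/100}|\ge m/50-E$, this gives $q\le1.1|H|$. ∎

## 6. Proof of Proposition 4

Put $u=r+1$. Suppose that $T=(A,B,C)$ is neither reducible nor $K_0u$-linear. All implied constants are independent of $K_0$, which is chosen last.

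Order the sets so that $a:=|A|\le|B|\le|C|$. Then $A,B$ are finite, $a\ge K_0u$, and $|G|\ge3a$.

For a finite or cofinite set $X$, put $d_X(t)=|X\setminus(X+t)|=\frac12|X\triangle(X+t)|$. This function is symmetric and subadditive. Write $d=d_A$ and $V_\rho=\{d\le\rho\}$.

Let $(X,Y,Z)$ be a trio with $\delta\ge-r$, and suppose that $d_X(t)<|X|$. Then $(X\cap(X+t),\,Y\cup(Y-t),\,Z)$ is a trio, so
$$d_Y(t)\le d_X(t)+h(Z)+r.\tag{5}$$

### Step 1. The three sets have $h<40u$

Otherwise apply Lemma 5 with $k=40u$. In case (a), $T$ is reducible. In case (b), Lemma 7 applies with $D=5u$. Both contradict our assumption.

By (5), it follows that
$$d_B(t),\,d_C(t)\le d(t)+41u\qquad\text{whenever }d(t)<a.\tag{6}$$

In Steps 2–4, $E$ is any number with $41u\le E=O(u)$.

### Step 2. Nearby periodic sets have small period

*If $A$ differs from an $H$-periodic set by at most $E$ elements, then $|H|=O(E)$.*

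We have $H\subseteq V_E$. Let $X$ be any set of $T$, and let $f_R$ be its density on the $H$-coset $R$. Rounding each trace to $\emptyset$ or $R$ changes
$$\sum_R|H|\min(f_R,1-f_R)\le2\sum_R|H|f_R(1-f_R)=\frac2{|H|}\sum_{t\in H}d_X(t)\le4E$$
elements, by (6). Lemma 7 now gives $|H|\le24E$.

### Step 3. Other trios through $A$

*Let $(A^*,X,Y)$ be a maximal trio with $\delta\ge-E$, $A\subseteq A^*$ and $|A^*\setminus A|\le E$. Then either $\min(|X|,|Y|)=O(E)$, or both $h(X)$ and $h(Y)$ are $O(E)$.*

Otherwise apply Lemma 5, with $E$ in place of $r$ and with $k$ a large constant multiple of $E$. We obtain a subgroup $L$ with $|L|\ge k/3$. In case (b), $A$ is within $6E$ of an $L$-periodic set.

In case (a), $A^*$ has at most one partial $L$-coset. Since $|A^*|<|G|/2$, we have $A^*+L\ne G$. The trace on the partial coset therefore has at most $\delta_A(L)+E\le2E$ elements. Again $A$ is within $O(E)$ of an $L$-periodic set. Both cases contradict Step 2.

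We shall combine Step 3 with the following observation. Let $(A,X,Y)$ be a trio of deficiency $\delta$ in which neither $X$ nor $Y$ can be enlarged. Put $A^*=G\setminus-(X+Y)$. Then $(A^*,X,Y)$ is maximal, with period $L=\operatorname{Stab}Y$. By (F1) and the inclusion $A+L\subseteq A^*$, either
$$|A^*\setminus A|\le-\delta,\qquad\text{or}\qquad|A^*\setminus A|=|L|-\delta\ \text{ and }\ \delta_A(L)\ge\delta.\tag{7}$$

### Step 4. Nearly critical subgroups are small

*If $H$ is finite, $A+H\ne G$ and $\delta_A(H)\ge-E$, then $|H|=O(E)$.*

Suppose that $|H|/E$ exceeds a sufficiently large constant. We have
$$|H|-E\le|(A+H)\setminus A|\le|H|+E.\tag{8}$$
By Step 1 and (F4), $A$ meets at least two $H$-cosets, so $a\ge|H|-E$. Every nonempty trace of $A$ has more than $20E$ elements, since otherwise (8) contradicts Step 2. By (F2), $B$ and $C$ miss more than $20E$ elements of each of their partial cosets.

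Call a coset $y$ meeting $B$ and a coset $z$ meeting $C$ *adjacent* if they occur together in a solution mod $H$. Write $N(v)$ for the set of neighbours of $v$. Write $\omega$ for the size of a trace, extended additively to sets of cosets. For every partial coset $v$ of $B$ or $C$,
$$|H|-E\le\omega(v)+\omega(N(v))\le|H|+2E.\tag{9}$$
Indeed, filling $v$ changes $\delta$ by exactly $|H|-\omega(v)-\omega(N(v))$. By (1), the change is at least $-2E$. If the result is a trio, the change is at most $h(A)+r\le E$. If it is not, then $\omega(N(v))\ge a\ge|H|-E$.

*First suppose that $A$ meets at least three cosets.* Then $|B|,|C|\ge2|H|-E$.

Let $z$ be adjacent to two distinct cosets $y,y'$. Filling both raises $\delta$ by at least $\omega(z)-4E$. If $C$ survives, then $\omega(z)\le5E$. If it does not, then $2|H|-E\le|C|\le2|H|+4E-\omega(z)$, and again $\omega(z)\le5E$. The same holds with $B$ and $C$ interchanged.

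Call a partial coset *light* if $\omega\le5E$. Any other partial coset has exactly one neighbour, and by (9) that neighbour has $\omega>19E$. So light cosets are adjacent only to light cosets. By (9), each has at least two neighbours.

Suppose that $B$ has $n\ge1$ light cosets. By (9), the light cosets of $C$ have total weight at most $n(|H|+2E)/2$. They do not exhaust $C$, which is cofinite or has at least $(|G|-r)/3$ elements. Delete them from $C$, and fill the light cosets of $B$. This gives a trio and raises $\delta$ by at least $n(|H|/2-6E)>E$, which is impossible.

So there are no light cosets, and every solution $(x,y,z)$ mod $H$ has $\omega(y)+\omega(z)\ge|H|-E$. Let $A_x$ be the trace of $A$ on $x$. After translation, the three traces form a trio in $H$ of deficiency at least $|A_x|-E>|A_x|/2$. By (F4), $A_x$ lies in a coset of a proper subgroup $H_x$ of $H$.

By (F2), this applies to every partial coset $x$ of $A$. Since $20E<|A_x|\le|H|/2$, (8) shows that there are exactly two such cosets, $x$ and $x'$. It also shows that $H_x,H_{x'}$ have index $2$ in $H$, and that $A$ is within $E$ of an $(H_x\cap H_{x'})$-periodic set. This contradicts Step 2.

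*Now suppose that $A$ meets exactly two cosets.* Each coset has at most two neighbours. By (F2) and (9), some partial coset $R$ of $B$ or $C$ has a trace $W$ with $|W|\ge|H|/4$. By (1) and (9), $\delta_A(W)\ge-2E$.

Put $Y=G\setminus-(A+W)$ and $X=G\setminus-(A+Y)\supseteq W$. Neither $X$ nor $Y$ can be enlarged in the trio $(A,X,Y)$, and $|Y|\ge|H|$.

We have $\operatorname{Stab}(A+H)=H$, since a larger stabilizer would give $h(A)\ge|H|-E$. It follows that $X\subseteq R$, so $h(X)=|X|\ge|H|/4$. It also follows that $L=\operatorname{Stab}(A+W)$ lies in $H$. It is a proper subgroup of $H$ because $A+W\ne A+R$.

Now $|A+L|\ge a+|L|-h(A)>2|L|$, so $A$ meets at least three $L$-cosets. By the case already proved, either $\delta_A(L)<-2E$ or $|L|=O(E)$. Then (7) gives $|A^*\setminus A|=O(E)$, and Step 3 is contradicted.

### Step 5. Atoms exist in every size, up to $O(u)$

Let $1\le k\le a$. Among the trios $(A,X,Y)$ with $|X|,|Y|\ge k$, first maximize $\delta$ and then minimize $|X|$. Write $(A,W,Y)$ for the result, and call $W$ a *$k$-atom*.

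Since $T$ is a candidate, $\delta\ge-r$. Also $|W|\le|Y|$, the set $W$ is finite, and neither $W$ nor $Y$ can be enlarged. From $|A+W|\le a+|W|+r$ we get
$$W-W\subseteq V_{|W|+r}.\tag{10}$$

Atoms have Hamidoune's intersection property:
$$|W\cap(W+t)|<k\qquad(t\notin\operatorname{Stab}W).\tag{11}$$
If this failed, $(A,W\cap(W+t),Y\cup(Y-t))$ would be a candidate with a smaller second set, so $d_Y(t)<d_W(t)$. But then $(A,W\cup(W+t),Y\cap(Y-t))$ would be a candidate with larger deficiency.

By (7) and Step 4, $|A^*\setminus A|=O(u)$. So Step 3 gives an integer $k_0=O(u)$, with $k_0>3r$, such that
$$h(W),\,h(Y)\le k_0/3\qquad\text{whenever }k_0\le k\le a.\tag{12}$$
From now on $k$ lies in this range. In particular $|\operatorname{Stab}W|\le h(W)\le k_0$.

*The set $W-W$ generates $G$.* Suppose it generates a proper subgroup $\Lambda$. By (12) and (F4), $\Lambda$ is infinite. If $A$ meets $n$ cosets of $\Lambda$, then $|A+W|\ge a+n(|W|-h(W))$, which forces $n=1$. The same argument applied to $B+A$ shows that $B$ lies in one coset. So $T$ is reducible via $\Lambda$, a contradiction.

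*A $k_0$-atom has size $w=O(u)$.* By the Cauchy–Schwarz inequality and (11),
$$\frac{a^2w^2}{a+w+r}\le\sum_t|A\cap(A+t)|\,|W\cap(W+t)|\le k_0aw+k_0a^2 .$$
If $w\ge a/3$, this gives $a\le20k_0$, which is false. So $w<a/3$, and $j=\lfloor a/(2(w+r))\rfloor\ge1$.

Put $Z=W-W$. By (F4), the $j$-fold sum of $Z$ has at least $\min(|G|,j|Z|/2)$ elements. By (10), it lies in $V_{a/2}$. Since $\sum_t|A\cap(A+t)|=a^2$, we have $|V_{a/2}|\le2a<|G|$. Therefore $|Z|\le4a/j=O(w)$. On the other hand, (11) gives $w^2\le k_0w+k_0|Z|$. So $w=O(u)$.

*Every $k$-atom has size $k+O(u)$.* We have shown that $G$ is generated by elements with $d=O(u)$. Also $V_{a/2}\ne G$. So the values of $d$ in $[0,a/2]$ have gaps $O(u)$, and there is a $t$ with $k_0<d(t)=O(u)$.

For any $k$-atom $W$, (5) and (12) give $0<d_W(t)=O(u)$. By (11),
$$k\le|W|\le k+O(u).\tag{13}$$

### Step 6. The balls $V_\rho$ have size $2\rho+O(u)$

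Let $0\le\rho<a$. Unless $\rho=O(u)$, (10) and (13) give an atom $W$ with $|W|\ge\rho-O(u)$ and $W-W\subseteq V_\rho$. Applying (F4) twice, we get
$$|X+V_\rho|\ge\min\big(|G|,\ |X|+2\rho-O(u)\big)\tag{14}$$
for every finite nonempty $X$. This is trivial when $\rho=O(u)$. In particular $|V_\rho|\ge2\rho-O(u)$.

On the other hand, $\sum_{\sigma=0}^{a-1}|V_\sigma|=\sum_t(a-d(t))=a^2$. Hence some $\sigma\in[a/2,a)$ has $|V_\sigma|\le2\sigma+O(u)<|G|$. For $\rho\le a/2$ we have $V_\rho+V_{\sigma-\rho}\subseteq V_\sigma$, so (14) gives $|V_\rho|\le2\rho+O(u)$.

Thus Lemma 8 applies with $R=a/2$ and $E=O(u)$. Let $H$ and $g$ be as in that lemma. Since $V_{R/1000}$ generates $G$, the group $G/H$ is cyclic with generator $g+H$. We call the image of an element in $G/H$ its *level*, and we use "progression" for $H$-progression.

### Step 7. Each set of $T$ is within $O(u)$ of a progression

By Lemma 8 and (6), we can choose $\ell\ge1$ with $\ell|H|=O(u)$ such that $d_X(\ell g)\le1.2\,\ell|H|$ for $X=A,B,C$. Let $f$ be the average of the functions $1_{X+t+jg}$ over $t\in H$ and $0\le j<\ell$. Then
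$$\|f-1_X\|_1=O(u),\qquad\sum_x|f(x)-f(x-g)|\le\frac{2d_X(\ell g)}\ell\le2.4|H|.$$
The sets $X_\theta=\{f>\theta\}$ are $H$-periodic, and the last sum equals $2\int_0^1d_{X_\theta}(g)\,d\theta$. So some $\theta\in[0.1,0.9]$ has $d_{X_\theta}(g)<2|H|$. For this $\theta$ we have $|X\triangle X_\theta|=O(u)$, and $X_\theta$ is a progression.

### Step 8. The exact bounds

By Step 7, the sets $B$ and $A+B=G\setminus-C$ are within $O(u)$ of progressions $Q$ and $S$. Both $Q$ and $G\setminus S$ have at least $a-O(u)$ elements.

For $x\in A$, the progression $x+Q$ has only $O(u)$ elements outside $S$. This confines $x$ to a single progression of size $|S|-|Q|+O(u)=|A|+O(u)$. The same argument applies to $B$.

After translating, $A$ and $B$ therefore lie in the progressions $P_A,P_B$ of levels $[0,i]$ and $[0,j]$. We may assume that each meets both end levels of its progression. There are only $O(u)$ *holes*, meaning elements of $P_A\setminus A$ or $P_B\setminus B$. Since $|G|\ge|A|+|B|+a$, the levels $0,\dots,i+j$ are distinct and do not exhaust $G/H$.

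An element of level $p\in[0,i+j]$ has $(\min(p,i,j,i+j-p)+1)|H|$ representations in $P_A+P_B$. Each hole destroys at most one of them. Hence $A+B$ contains all levels in $[\lambda,i+j-\lambda]$ in full, for some integer $\lambda=O(u/|H|)$. For $K_0$ large we have $i,j\ge10\lambda$.

Take $x_0,x_1\in A$ of levels $0$ and $i$. Split $B$ into the part $B^-$ of level at most $j_0=\lfloor j/2\rfloor$ and the remaining part $B^+$. The sets $x_0+B^-$ and $x_1+B^+$, and the full levels $j_0+1,\dots,j_0+i$, are disjoint subsets of $A+B$. Thus $|A+B|\ge|B|+i|H|$. Together with the symmetric argument, this gives
$$|P_A\setminus A|\le r+|H|,\qquad|P_B\setminus B|\le r+|H|.$$

Let $P$, with levels $[p+1,p'-1]$, be the maximal run of full levels of $A+B$ containing $[\lambda,i+j-\lambda]$. Some element of level $p$ is missing from $A+B$. This forces $(p+1)|H|$ holes in the lowest $p+1$ levels of $P_A$ and $P_B$. Similarly, level $p'$ forces $(i+j-p'+1)|H|$ holes at their upper ends. These two sets of holes are disjoint, so
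$$|A|+|B|\le(p'-p)|H|=|P|+|H|.$$
Hence $|(A+B)\setminus P|\le r+|H|$, which completes (L1).

The trio $(P_A,P_B,G\setminus-(P_A+P_B))$ is within $O(u)$ of $T$ and gives (L2). So $T$ is $K_0u$-linear for $K_0$ large. This contradiction proves Proposition 4. ∎

## 7. Proofs of the theorems

**Proof of Theorem 1.** We may assume that $0\in A\cap B$ and that $A\cup B$ generates $G$. Then $T=(A,B,G\setminus-(A+B))$ is not reducible via any infinite subgroup.

If $T$ is not reducible, put $L=G$ and $T_L=T$. Otherwise let $L$ be of least order such that $T$ is reducible via $L$. Then $T_L$ is not reducible, because a reduction of $T_L$ is also a reduction of $T$.

The properties of the core in Section 2 give assertions (1) and (2) of the theorem, and show that $(A_1,B_1)$ has excess $r$. Proposition 4, applied to $T_L$, gives assertion (3). ∎

**Proof of Theorem 2.** By Kneser's theorem, saturating the pair adds at most $u$ elements. The saturated pair descends to $G/H_0$, where it has aperiodic sumset and excess $r$ with $0\le r+1\le u/|H_0|$. It suffices to obtain there a pair of negative excess by changing $O(r+1)$ elements of the two sets and their sumset.

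If $r=-1$, there is nothing to do. Otherwise apply Theorem 1. Replacing $A_1,B_1$ by other nonempty subsets of $L$ leaves the sumset unchanged outside $L$. The new full pair has the same excess as the new pair in $L$. So it suffices to modify $(A_1,B_1)$.

* If $|A_1|=O(r+1)$, replace $A_1$ by one of its points. The sumset loses $|A_1|+r$ elements. A small $B_1$ is treated in the same way.
* If $c=|L\setminus(A_1+B_1)|=O(r+1)$, choose $s\in L\setminus(A_1+B_1)$ and replace $B_1$ by $L\setminus(s-A_1)$. This adds $c+r$ elements. The two sizes now sum to $|L|$, and the new sumset lies between $A_1+B_1$ and $L\setminus\{s\}$.
* Otherwise take the trio $(Q_A,Q_B,Q_C)$ from (L2). The progression $S=L\setminus-Q_C$ contains $Q_A+Q_B$ and exceeds it by at most one level. If the two are equal, use $(Q_A,Q_B)$. If not, add to $Q_A$ one point of the adjacent level at the appropriate end, so that the sumset becomes $S$.

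In each case the new pair has negative excess, and $O(r+1)$ elements have changed. ∎

**Proof of Theorem 3.** Saturating lowers $r$ by the number of elements added. So it suffices to prove (L1) for the maximal trio $T$ of a saturated pair, now allowing $r=-1$.

For $r=-1$ this is Kemperman's theorem in the form of [BDM]. That form says that a maximal trio with $\delta>0$, none of whose sets lies in a coset of a proper subgroup, is a pure or impure *chord*. In particular, each of its sets lies in an $H$-progression with fewer than $|H|$ further elements, for a common $H$ and generator.

For $r\ge0$, Proposition 4 gives (L1) unless $T$ is reducible. If $T$ is reducible via $L$, then $A$ meets at least two $L$-cosets. It therefore contains a full one, so $|L|\le|A|$.

Choose such an $L$ of largest order. The triple $T/L$ has deficiency $2$ and exactly one solution, and each of its sets has at least two elements. By the choice of $L$, alternative (i) of Lemma 6 fails. So $G/L$ is cyclic and the three images are intervals. Each set of $T$ has only one partial $L$-coset, so (L1) holds with $H=L$. ∎

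## References

* [BG] I. Bardaji and D. J. Grynkiewicz, Long arithmetic progressions in small sumsets, *Integers* 10 (2010).
* [BDM] T. Boothby, M. DeVos and A. Montejano, A new proof of Kemperman's theorem, *Integers* 15 (2015), A15; arXiv:1301.0095.
* [CI] M. Christ and M. Iliopoulou, Inequalities of Riesz–Sobolev type for compact connected Abelian groups, arXiv:1808.08368.
* [DF] J.-M. Deshouillers and G. A. Freiman, A step beyond Kneser's theorem for abelian finite groups, *Proc. London Math. Soc.* 86 (2003), 1–28.
* [F] G. A. Freiman, *Foundations of a Structural Theory of Set Addition*, Amer. Math. Soc., 1973.
* [Gr] J. T. Griesmer, Semicontinuity of structure for small sumsets in compact abelian groups, *Discrete Analysis* 2019:18.
* [G1] D. J. Grynkiewicz, A step beyond Kemperman's structure theorem, *Mathematika* 55 (2009), 67–114.
* [G2] D. J. Grynkiewicz, The $3k-4$ theorem modulo a prime: high density for $A+B$, arXiv:2402.15028.
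* [H1] Y. O. Hamidoune, An isoperimetric method in additive theory, *J. Algebra* 179 (1996), 622–630.
* [H2] Y. O. Hamidoune, Hyper-atoms and the Kemperman's critical pair theory, arXiv:0708.3581.
* [H3] Y. O. Hamidoune, A structure theory for small sum subsets, *Acta Arith.* 147 (2011), 303–327.
* [Ke] J. H. B. Kemperman, On small sumsets in an abelian group, *Acta Math.* 103 (1960), 63–88.
* [L] V. F. Lev, Small doubling in cyclic groups, arXiv:2010.03410.
* [LS] V. F. Lev and P. Y. Smeliansky, On addition of two distinct sets of integers, *Acta Arith.* 70 (1995), 85–91.
* [T] T. Tao, An inverse theorem for an inequality of Kneser, arXiv:1711.04337.
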